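\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\HH}{\mathcal H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\DM}{\mathrm{DM}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[Motives of classifying spaces]{On the motives of classifying spaces of projective linear groups}
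\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine for which $n$ the classifying space of $\PGL_n$ has a mixed Tate motive. This is the case if and only if $n$ is divisible neither by $8$ nor by the square of an odd prime. The obstruction is a zero-cycle that is detected by a Pfaffian of commutators, but by no cohomological invariant of the same degree.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sIntro}

We work over an algebraically closed field $k$ of characteristic zero and fix a compatible system of roots of unity in it. For a commutative ring $R$, let $\DM(k;R)$ be Voevodsky's category of motives with coefficients in $R$, with arbitrary direct sums and with $R(1)$ inverted. The motive of a smooth variety $X$ is denoted by $M(X)$.

\begin{definition}\label{dTateMotive}
An object of $\DM(k;R)$ is \emph{mixed Tate} if it belongs to the localising subcategory generated by the objects $R(j)$, $j\in\Z$.
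\end{definition}

This subcategory is closed under direct summands. It contains the motive of every smooth variety that can be cut into pieces of the form $\A^a\times\Gm^b$.

\begin{definition}\label{dTateStack}
Let a linear algebraic group $H\subset\GL_N$ act on a smooth variety $Y$ with a linearised ample line bundle. The stack $[Y/H]$ is \emph{mixed Tate} with coefficients in $R$ if $M((Y\times\GL_N)/H)$ is. If $Y$ is a point we write $BH$ for this stack.
\end{definition}

The embedding of $H$ plays no role, see Lemma \ref{lFormal}. The notion is due to Totaro \cite{To16}, who formulates it in terms of motives with compact support. He showed that $BH$ is mixed Tate for many familiar groups, and that it is not for finite groups $H$ whose linear quotients have a nontrivial unramified Brauer group. The latter obstruction is not available for connected groups, since their unramified Brauer groups vanish \cite{Sa85}, \cite{Bo87}. The basic test case among connected groups is $\PGL_n$, whose torsors are the central simple algebras of degree $n$. We settle this case for all $n$. The positive half of the answer reads as follows.

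\begin{theorem}\label{tMain1}
Let $p$ be a prime and $q$ the largest power of $p$ dividing $n$. If $q\in\{1,p,4\}$, then $B\PGL_n$ is mixed Tate with coefficients in $\Z_{(p)}$. If this condition holds for every $p$, then $B\PGL_n$ is mixed Tate with coefficients in $\Z$.
\end{theorem}

For the negative half, let $\mathcal M_{n,s}$ be the smooth variety of conjugacy classes of $s$-tuples of matrices that generate the full algebra of $n\times n$ matrices.

\begin{theorem}\label{tMain2}
Suppose that $p$ is an odd prime and $p^2\mid n$, or that $p=2$ and $8\mid n$. Then $B\PGL_n$ is \emph{not} mixed Tate with coefficients in $\F_p$. Neither is $M(\mathcal M_{n,s})$, for any $s\ge2$.
\end{theorem}

Thus, with integral coefficients, \emph{$B\PGL_n$ is mixed Tate exactly when $n$ is squarefree or four times an odd squarefree number}. In particular $\PGL_9$ and $\PGL_{25}$ do not behave like $\PGL_4$. It also follows that $\mathcal M_{9,2}$ cannot be cut into products of affine spaces and tori, although its number of points over a finite field is a polynomial in the size of the field \cite{Re06}.

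\begin{remark}\label{rContext}
The following earlier work is closest to our results and methods.
\begin{enumerate}
\item
Vistoli \cite{Vi07} described the Chow ring of $B\PGL_p$ by stratifying representations. Bergh \cite{Be16} computed the classes of $B\PGL_2$ and $B\PGL_3$ in the Grothendieck ring of stacks. Theorem \ref{tMain1} is proved by the stratification method as well, combined with the Becker--Gottlieb transfer in its motivic form \cite{Le19}.
\item
Determinants of tuples in finite abelian groups were used as birational invariants of group actions by Reichstein and Youssin \cite{RY02}. In Section \ref{sForms} we show that a function of this kind obeys a reciprocity law on curves, by the method of two-dimensional residues familiar from \cite{Ka86}. To see that the function does not come from Galois cohomology, we pass from $\PGL_n$ to a twisted torus by taking residues, as Merkurjev does in \cite{Me10}. We then use that invariants of low degree are polynomial functions of the torsor, a phenomenon studied for tori in \cite{BM13}.
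\end{enumerate}
\end{remark}

\section{Some forms on commuting tuples}\label{sForms}

In this section $p$ is a prime, $G=\PGL_n$, and $p^r$ with $r\ge1$ is the largest power of $p$ dividing $n$. We put $d=2r$ and write $H^*(F)$ for the Galois cohomology of a field $F$ with coefficients in $\F_p$.

\begin{definition}\label{dLocalForm}
A \emph{local $e$-form} on a finite group $\Gamma$ is a function $\phi$ from commuting $e$-tuples in $\Gamma$ to $\F_p$ with the following properties.
\begin{enumerate}
\item It is invariant under simultaneous conjugation.
\item It changes sign when two entries are exchanged, and it vanishes when two entries agree.
\item For commuting $g_1,\dots,g_{e-1}$, the map $h\mapsto\phi(g_1,\dots,g_{e-1},h)$ is a homomorphism on their common centraliser.
\end{enumerate}
\end{definition}

Local $0$-forms are constants and local $1$-forms are homomorphisms. If $\phi$ is a local $e$-form and $g\in\Gamma$, then $\phi(g,-)$ is a local $(e-1)$-form on the centraliser $Z(g)$.

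For commuting $g,h\in G$ the commutator of lifts to $\GL_n$ lies in $\mu_n$. Let $\omega(g,h)\in\Z/p^r$ be its $p$-primary component, and identify the $p$-torsion of $\Z/p^r$ with $\F_p$. For a commuting $d$-tuple in $G$ put
\begin{gather}\label{fPfaffian}
\varphi(g_1,\dots,g_d)=
\begin{cases}
\Pf\bigl(\omega(g_a,g_b)\bigr)_{a,b}\in\F_p&\text{if }p\,\omega(g_a,g_b)=0\text{ for all }a,b,\\
0&\text{otherwise.}
\end{cases}
\end{gather}
In other words, $\varphi$ is the top divided power of $\omega$ wherever $\omega$ has exponent $p$, and it is extended by zero.

\begin{lemma}\label{lPfaffian}
The restriction of $\varphi$ to any finite subgroup of $G$ is a local $d$-form.
\end{lemma}

\begin{proof}
Only property (3) needs an argument. Replacing $g_1,\dots,g_{d-1}$ by their $p$-primary components does not change the values of $\omega$ and can only enlarge their common centraliser $Z$. So assume that they have $p$-power order. We regard $\omega$ as an alternating form on $\Lambda=\Z^{d-1}$, which we map to $G$ by means of the $g_a$.

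If this form is not killed by $p$, or if its rank over $\F_p$ is less than $d-2$, then $\varphi(g_1,\dots,g_{d-1},-)$ is identically zero. Otherwise its kernel $\Lambda_0$ has index $p^{2r-2}$ in $\Lambda$. Let $\Xi$ be the image of the homomorphism
\[
Z\to\Hom(\Lambda_0,\Z/p^r),\qquad h\mapsto\omega(-,h).
\]
The lifts of the elements of $\Lambda_0$ are semisimple and commute with the lifts of all elements of $\Lambda$. Each of their joint eigenspaces in $k^n$ is a projective representation of $\Lambda/\Lambda_0$ with nondegenerate commutator form. Its dimension is therefore divisible by $p^{r-1}$. An element of $Z$ permutes these eigenspaces, twisting the eigencharacter by its image in $\Xi$. So $\Xi$ permutes them freely and preserves their dimensions. Hence $p^{r-1}|\Xi|$ divides $n$, and $|\Xi|\le p$.

Choose $h_0\in Z$ whose image generates $\Xi$. Given $h\in Z$, write its image as $u$ times that of $h_0$, with $0\le u<|\Xi|$. Since $\omega$ is nondegenerate on $\Lambda/\Lambda_0$, there is a $v\in\Lambda$ with
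\[
\omega(-,h)=u\,\omega(-,h_0)+\omega(-,v)\quad\text{on }\Lambda .
\]
If $u=0$, the Gram matrix of $(g_1,\dots,g_{d-1},h)$ is killed by $p$ and degenerate, so $\varphi$ vanishes on this tuple. If $u\ne0$, that Gram matrix arises from the one of $(g_1,\dots,g_{d-1},h_0)$ by a change of basis over $\Z/p^r$ of determinant $u$. In both cases
\[
\varphi(g_1,\dots,g_{d-1},h)=u\,\varphi(g_1,\dots,g_{d-1},h_0),
\]
which proves (3).
\end{proof}

We call $k$ a \emph{$0$-local field}. An \emph{$\ell$-local field} is a complete discretely valued field containing $k$ whose residue field is $(\ell-1)$-local. Such a field $L$ is isomorphic to $k((t_1))\cdots((t_\ell))$, and its finite extensions are again $\ell$-local. Its absolute Galois group $\Gal(L)$ is $\hat\Z^\ell$. So $H^*(L)$ is the algebra of continuous alternating multilinear forms on $\Gal(L)$. We normalise residue maps by $\partial((\pi)\cup c)=c$, for a uniformiser $\pi$ and an unramified class $c$. Composing $\ell$ of them gives an isomorphism
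\[
\res_L\colon H^\ell(L)\to\F_p .
\]
For a finite extension $L'/L$ the degree is the product of the $\ell$ ramification indices, whence
\begin{gather}\label{fDegree}
\res_{L'}(c_{L'})=[L':L]\,\res_L(c).
\end{gather}

Let $\phi$ be a local $e$-form on $\Gamma$ and $\rho\colon\Gal(L)\to\Gamma$ a continuous homomorphism. Then $\rho^*\phi$ is alternating and multilinear, so it is a class in $H^e(L)$. It depends only on the conjugacy class of $\rho$. Over a field that is not local there need be no such class. Nevertheless the classes over the completions of a function field behave as if they had a common origin.

\begin{proposition}\label{pReciprocity}
Let $C$ be an integral regular projective curve over an $\ell$-local field $L$, with function field $F$. Let $\rho\colon\Gal(F)\to\Gamma$ be a continuous homomorphism to a finite group and $\phi$ a local $e$-form on $\Gamma$. Let $u\in H^{\ell+1-e}(F)$ belong to the subring generated by $H^1(F)$. For a closed point $x\in C$, let $\rho_x$ be the restriction of $\rho$ to the $(\ell+1)$-local field $F_x$. Then
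\[
\sum_{x\in C}\res_{F_x}(u\cup\rho_x^*\phi)=0 .
\]
\end{proposition}

\begin{proof}
Fix finitely many functions in terms of which $u$ can be written. If they are units at $x$ and $\rho$ is unramified at $x$, then $u\cup\rho_x^*\phi$ comes from $H^{\ell+1}(L(x))=0$. So the sum is finite.

We use induction on $\ell$. If $\ell=0$, then $e\le1$ and all the classes $u\cup\rho_x^*\phi$ come from one element of $H^1(F)=F^*/F^{*p}$. The claim then says that a principal divisor has degree zero.

Now let $L=L_0((t))$. Choose a regular projective model $\mathcal C$ of $C$ over $L_0[[t]]$ and a strict normal crossing divisor $D$ containing the special fibre, such that off $D$ our functions are units and $\rho$ is unramified. Let $Y$ be a component of $D$ and $P\in Y$ a closed point of $\mathcal C$. Completing the fraction field of $\hat{\mathcal O}_{\mathcal C,P}$ along $Y$ gives an $(\ell+1)$-local field $F_{Y,P}\supset F$. Let $r(Y,P)\in\F_p$ be the image under $\res_{F_{Y,P}}$ of the class $u\cup\rho^*\phi$ formed over this field. We make three observations.

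\begin{enumerate}
\item[(I)] \emph{For fixed $P$ we have $\sum_{Y\ni P}r(Y,P)=0$.}
Write $\hat{\mathcal O}_{\mathcal C,P}=\kappa[[x,y]]$, where $\kappa$ is $(\ell-1)$-local and $D$ is given by $x=0$ or by $xy=0$. In the first case the complement of $D$ has fundamental group $\hat\Z^{\ell}$ by Abhyankar's lemma, so our class of degree $\ell+1$ vanishes. In the second case the fundamental group is $\hat\Z^{\ell+1}$, and the Galois groups of $\kappa((x))((y))$ and $\kappa((y))((x))$ both map isomorphically to it. Our two classes come from one class on this group. The two iterated residues of that class differ by a sign.

\item[(II)] \emph{For a fixed component $Y$ of the special fibre we have $\sum_{P\in Y}r(Y,P)=0$.}
Let $F_Y$ be the completion of $F$ along $Y$, with uniformiser $\pi$ and residue field $F_0=L_0(Y)$. The Kummer character of $\pi$ gives a decomposition $\Gal(F_Y)=\hat\Z\times\Gal(F_0)$. On this group $\rho$ amounts to an element $g\in\Gamma$ and a homomorphism $\rho_0\colon\Gal(F_0)\to Z(g)$. Put $\phi'=\phi|_{Z(g)}$ and $\phi''=\phi(g,-)$. Write $u=u'+(\pi)\cup u''$ over $F_Y$, with $u',u''$ in the subring generated by $H^1(F_0)$. Terms of negative degree are understood to be zero. The field $F_{Y,P}$ has uniformiser $\pi$ and residue field $(F_0)_P$, and over it
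\[
\rho^*\phi=\rho_{0,P}^*\phi'+(\pi)\cup\rho_{0,P}^*\phi'' .
\]
Therefore
\[
r(Y,P)=\res_{(F_0)_P}\bigl(u''\cup\rho_{0,P}^*\phi'+(-1)^{\deg u}\,u'\cup\rho_{0,P}^*\phi''\bigr).
\]
The sum over $P$ vanishes by the induction hypothesis for the curve $Y$ over $L_0$ and the group $Z(g)$.

\item[(III)] A horizontal component $Y$ of $D$ is the closure of a closed point $x\in C$. It has exactly one closed point $P$, and $F_{Y,P}=F_x$.
\end{enumerate}

By (II) and (III), the sum in the Proposition is the sum of all the $r(Y,P)$. This is zero by (I).
\end{proof}

There is a finite subgroup $\Gamma_n\subset G$ such that every $G$-torsor over every field containing $k$ is induced from a $\Gamma_n$-torsor \cite{CGR06}. For a $G$-torsor $\xi$ over an $\ell$-local field $L$, choose such a reduction $\rho\colon\Gal(L)\to\Gamma_n$ and put
\[
\varphi(\xi)=\rho^*\varphi\in H^d(L).
\]
The form $\rho^*\omega$ is the $p$-primary part of the image of $\xi$ in $H^2(L,\mu_n)$. Hence $\varphi(\xi)$ may be computed from any reduction to any finite subgroup of $G$, and it is compatible with embeddings of local fields.

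From now on $K=k((t_1))\cdots((t_d))$. Recall that the Suslin homology group $H_0^S(X_K,\F_p)$ of a smooth variety $X$ is the group of zero-cycles on $X_K$ with coefficients in $\F_p$, modulo the cycles $W(0)-W(1)$. Here $W$ runs over the integral closed subschemes of $\A^1_K\times X_K$ that are finite and surjective over $\A^1_K$.

\begin{corollary}\label{cSuslin}
Let $\xi$ be a $G$-torsor over a smooth $k$-variety $X$. Then $y\mapsto\res_{K(y)}\varphi(\xi_y)$ defines a homomorphism
\[
\Phi\colon H_0^S(X_K,\F_p)\to\F_p .
\]
\end{corollary}

\begin{proof}
Given $W$, let $C$ be its regular projective model and $w\colon C\to\P^1$ the induced map. The normalisation of $W$ is $C^\circ=w^{-1}(\A^1)$, and $W(0)-W(1)$ is the push-forward of the divisor of $f=w/(w-1)$. Reduce $\xi$ to $\Gamma_n$ over the function field $F$ of $C$, and apply Proposition \ref{pReciprocity} to $\varphi$ and $u=(f)$.

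If $x\notin C^\circ$, then $f(x)=1$. So $f$ is a $p$-th power in $F_x$ and the term at $x$ is zero. If $x\in C^\circ$, then by Hensel's lemma $\xi$ becomes isomorphic over $F_x$ to the pull-back of its fibre $\xi_x$. So the term at $x$ is $\operatorname{ord}_x(f)\res_{K(x)}\varphi(\xi_x)$. By (\ref{fDegree}), these terms add up to $\Phi(W(0)-W(1))$.
\end{proof}

A commuting $d$-tuple $g$ of elements of finite order in $G$ defines a torsor $\xi_g$ over $K$: send the basis of $\Gal(K)$ dual to $t_1,\dots,t_d$ to $g_1,\dots,g_d$. Then $\res_K\varphi(\xi_g)=\pm\varphi(g)$.

Write $k^n=(k^p)^{\otimes r}\otimes k^{n/p^r}$. Let $\sigma_i,\chi_i\in G$ act on the $i$-th factor $k^p$ by the cyclic shift and by $\operatorname{diag}(1,\zeta_p,\dots,\zeta_p^{p-1})$ respectively. The tuple
\[
g^0=(\sigma_1,\dots,\sigma_r,\chi_1,\dots,\chi_r)
\]
is a basis of an elementary abelian group on which $\omega$ is nondegenerate. Hence
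\begin{gather}\label{fNonzero}
\varphi(g^0)\neq0 .
\end{gather}
By contrast, Galois cohomology does not see this tuple in degree $d$. As usual, a \emph{cohomological invariant} of $G$ of degree $d$ is a natural transformation $H^1(-,G)\to H^d(-)$ on fields containing $k$.

\begin{proposition}\label{pInvariants}
Suppose that $p$ is odd and $r\ge2$, or that $p=2$ and $r\ge3$. Then every cohomological invariant $a$ of $G$ of degree $d$ vanishes on $\xi_{g^0}$.
\end{proposition}

\begin{proof}
Put $\psi(g)=\res_Ka(\xi_g)$. We will use twice the following fact.
\begin{quote}
$(\ast)$ If $\xi_g$ is induced from a finite abelian subgroup with fewer than $d$ generators, then $\psi(g)=0$.
\end{quote}
Indeed, by Kummer theory such a torsor is defined over a field of transcendence degree less than $d$ over $k$, where $H^d$ vanishes.

Let $j=2$ if $p$ is odd and $j=3$ if $p=2$. Let $E=\langle\sigma_1,\dots,\sigma_j\rangle$ and let $T$ be the diagonal torus of $\PGL((k^p)^{\otimes j})\subset G$. So $T$ is the group of functions $E\to k^*$ modulo constants, and $T^E=\langle\chi_1,\dots,\chi_j\rangle$. Put $B=T[p^2]$ and $\Gamma=B\rtimes E$. The tuple $h$ formed by the last $d-j$ entries of $g^0$ centralises $\Gamma$.

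For a field $F$, a $\Gamma$-torsor over $F$ together with $h$ defines a $G$-torsor over $F((t_{j+1}))\cdots((t_d))$. Applying $a$ and taking $d-j$ residues, we get a cohomological invariant of $\Gamma$ of degree $j$. With coefficients in $\Q/\Z$, it comes from a class $c\in H^j(\Gamma,\Q/\Z)$. To see this, let $U$ be an open subset of a representation on which $\Gamma$ acts freely, with complement of codimension at least $3$. The invariants of degree $j$ form the group $H^0(U/\Gamma,\HH^j(\Q/\Z))$ by \cite[Part I, Appendix C]{GMS03}. In the Bloch--Ogus spectral sequence, $H^j(\Gamma,\Q/\Z)=H^j(U/\Gamma,\Q/\Z)$ maps onto this group if $j=2$. If $j=3$, the cokernel embeds in $\mathrm{CH}^2(U/\Gamma)\otimes\Q/\Z$, which is zero since $\mathrm{CH}^2(U/\Gamma)$ is torsion; compare \cite{Pe08}. Consequently, for a suitable embedding $\F_p\subset\Q/\Z$,
\begin{gather}\label{fTorus}
\psi(\rho(e_1),\dots,\rho(e_j),h)=\langle\rho^*c,[\Z^j]\rangle\quad\text{for all }\rho\colon\Z^j\to\Gamma .
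\end{gather}
If $\rho$ takes values in $B$, this is zero. For then the tuple lies in the product of $T$ with the group generated by the $\sigma_i,\chi_i$ with $i>j$, and $(\ast)$ applies because $T$-torsors over fields are trivial.

For $I\subset\{1,\dots,j\}$ let $s_I\colon B^j\rtimes E\to\Gamma$ add up the coordinates with index in $I$. We claim that
\[
c'=\sum_I(-1)^{j-|I|}s_I^*c=0 .
\]
Let $\pi_i$ be the endomorphism of $B^j\rtimes E$ that kills the $i$-th coordinate. The class $c'$ lies in the image of the idempotent $\prod_i(1-\pi_i^*)$, which acts on the Hochschild--Serre spectral sequence. On $H^b(B^j,\Q/\Z)$ its image is the reduced cohomology of the $j$-fold smash power of the classifying space of $B$. This vanishes for $b<j$ and equals $\Hom(B^{\otimes j},\Q/\Z)$ for $b=j$. So $c'$ is determined by a multilinear form on $B$. The value of this form at $(b_1,\dots,b_j)$ is, up to sign, the number (\ref{fTorus}) for $\rho(e_i)=b_i$. It is therefore zero, and the claim follows.

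Let $\Z^j$ act on $B$ through $e_i\mapsto\sigma_i$. A cocycle $x\colon\Z^j\to B$ defines a homomorphism $\rho_x\colon\Z^j\to\Gamma$. Let $f(x)$ be the corresponding value of (\ref{fTorus}), so that $f(0)=\psi(g^0)$. The vanishing of $c'$ gives
\begin{gather}\label{fDifference}
\sum_I(-1)^{|I|}f\Bigl(\sum_{i\in I}x_i\Bigr)=0\quad\text{for all cocycles }x_1,\dots,x_j .
\end{gather}

The module $\mu_{p^2}^E$ of functions $E\to\mu_{p^2}$ is coinduced from $(p\Z)^j$, and $B=\mu_{p^2}^E/\mu_{p^2}$. By Shapiro's lemma we obtain an exact sequence
\[
H^1(\Z^j,B)\xrightarrow{\ \delta\ }H^2(\Z^j,\mu_{p^2})\to H^2((p\Z)^j,\mu_{p^2}).
\]
The second map is zero, so $\delta$ is onto. As an alternating form, $\delta(x)$ is the commutator form of $\rho_x$ up to sign.

Suppose that $\delta(x)$ has order $p^2$. Then some $\rho_x(e_i)^p$ is nontrivial. It lies in $T$ and commutes with the image of $\rho_x$, so it lies in $T^E=\langle\chi_1,\dots,\chi_j\rangle$. Hence the abelian $p$-group generated by $\rho_x(e_1),\dots,\rho_x(e_j),h$ needs fewer than $d$ generators, and $f(x)=0$ by $(\ast)$.

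If $p$ is odd, choose $x_1=x_2$ with $\delta(x_1)$ of order $p^2$. If $p=2$, choose $x_1,x_2,x_3$ mapping to a basis of $H^2(\Z^3,\mu_4)\simeq(\Z/4)^3$. In either case $\delta(\sum_{i\in I}x_i)$ has order $p^2$ for every nonempty $I$. So (\ref{fDifference}) reduces to $f(0)=0$.
\end{proof}

\section{Proofs of main results}\label{sProofs}

We first collect the formal properties of Definition \ref{dTateStack}; compare \cite{To16}. The coefficient ring $R$ is fixed, and we abbreviate ``mixed Tate'' to ``Tate''.

\begin{lemma}\label{lFormal}
Let $H$ act on a smooth variety $Y$.
\begin{enumerate}
\item[(a)] Suppose that $Y$ has a finite stratification by smooth invariant subvarieties $Y_i$. If all but one of the stacks $[Y/H]$, $[Y_i/H]$ are Tate, then so is the remaining one.
\item[(b)] Let $\mathcal E$ be a nonzero equivariant vector bundle on $Y$. Let $Y'$ be an equivariant torsor under $\mathcal E$, or $\mathcal E\setminus0$, or $\P(\mathcal E)$, or the frame bundle of $\mathcal E$. Then $[Y'/H]$ is Tate if and only if $[Y/H]$ is.
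\item[(c)] Suppose that $Y$ is projective and carries an equivariant vector bundle of rank $\dim Y$ with top Chern number $1$. If $[Y/H]$ is Tate, then so is $BH$.
\item[(d)] Suppose that $H$ is a closed subgroup of a connected group $H'$ and that the Euler characteristic $\chi(H'/H)$ is invertible in $R$. If $BH$ is Tate, then so is $BH'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the Gysin triangles.

For (b) put $X=(Y\times\GL_N)/H$ and let $m$ be the rank of $\mathcal E$. Torsors under $\mathcal E$ and $\P(\mathcal E)$ are covered by homotopy invariance and the projective bundle formula. The motive attached to $\mathcal E\setminus0$ is the fibre of the top Chern class $M(X)\to M(X)(m)[2m]$. If this fibre is Tate, then the Chern class becomes an isomorphism modulo Tate motives. As it is nilpotent, $M(X)$ is then Tate. The converse is clear. The frame bundle is a tower of bundles of the types just treated. This case also shows that Definition \ref{dTateStack} does not depend on the embedding $H\subset\GL_N$.

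For (c) put $X_0=\GL_N/H$ and $m=\dim Y$. The Gysin map, the top Chern class and the projection give morphisms
\[
M(X_0)(m)[2m]\to M(X)\to M(X)(m)[2m]\to M(X_0)(m)[2m]
\]
whose composite is the identity.

For (d) embed $H'$ in $\GL_N$ and consider the fibre bundle $X_0=\GL_N/H\to X_0'=\GL_N/H'$. Choose an $H'$-equivariant projective compactification of $H'/H$ with strict normal crossing boundary. By the Gysin triangles, the relative motive $P\in\DM(X_0';R)$ of $X_0$ is built from Tate twists of motives of smooth projective $X_0'$-schemes. So $P$ is dualisable. The trace of the diagonal $P\to P\otimes P$ is a morphism $R\to P$, the Becker--Gottlieb transfer. Its composite with $P\to R$ is the trace of the identity of $P$. This lies in $\Hom(R,R)=R$ and equals $\chi(H'/H)$, as one sees on a fibre. Hence $M(X_0')$ is a direct summand of $M(X_0)$.
\end{proof}

By (b), diagonalisable groups and products of general linear groups have Tate classifying spaces. By homotopy invariance, a group may always be replaced by a Levi factor. Thus $[Y/H]$ is Tate whenever $H$ has finitely many orbits on $Y$ and the Levi factors of the stabilisers have Tate classifying spaces.

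\begin{lemma}\label{lEuclid}
Put $L(n_1,\dots,n_s)=(\GL_{n_1}\times\dots\times\GL_{n_s})/\Gm$. If $B\PGL_m$ is Tate for every common divisor $m$ of the $n_i$, then $BL(n_1,\dots,n_s)$ is Tate.
\end{lemma}

\begin{proof}
We omit the $n_i$ that are zero and use induction on $\sum n_i$. There is nothing to prove if $s=1$. Otherwise the group acts on $\Hom(k^{n_1},k^{n_2})\setminus0$ with one orbit for each rank $i\ge1$. The stabiliser has Levi factor $L(n_1-i,i,n_2-i,n_3,\dots,n_s)$. The new sequence has a smaller sum, and its common divisors divide all the $n_1,\dots,n_s$. Now apply Lemma \ref{lFormal} (a) and (b).
\end{proof}

\begin{lemma}\label{lThreePlanes}
Let $U_1,U_2,U_3$ be nondegenerate quadratic spaces of dimension two, and let $H=S(\OO(U_1)\times\OO(U_2)\times\OO(U_3))/\{\pm1\}$. Then $BH$ is Tate.
\end{lemma}

\begin{proof}
The group $\OO(U_i)$ has two orbits on $\P(U_i)$, with diagonalisable stabilisers. So $H$ has finitely many orbits on $\P(U_1)\times\P(U_2)\times\P(U_3)$, again with diagonalisable stabilisers, and the quotient stack is Tate. The bundles $U_i\otimes\mathcal O(1)$ on $\P(U_1)$ are $H$-equivariant. By Lemma \ref{lFormal} (b), the product of $\P(U_1)$ with any number of copies of the $\P(U_i)$ therefore has a Tate quotient stack.

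Put $Y=(\Hom(U_1,U_2)\setminus0)\times(\Hom(U_1,U_3)\setminus0)$. It suffices to show that $[Y/H]$ is Tate. The maps $U_1\to U_i$ of rank one form a $\Gm$-torsor over $\P(U_1)\times\P(U_i)$. Hence the two smooth divisors in $Y$ where one of the maps has rank one have Tate quotient stacks, and so does their intersection. It remains to treat the open set $Y^\circ$ of pairs of isomorphisms $(f_2,f_3)$.

The normal subgroup $S(\OO(U_2)\times\OO(U_3))$ of $H$ acts freely on $Y^\circ$, and the quotient group is $\bar H=\OO(U_1)/\{\pm1\}\simeq\OO_2$. Choose orthonormal bases. Let $q_i\in W=S^2U_1^*$ be the pull-back of the form on $U_i$, and let $\Delta=\det f_2\det f_3$. The quotient variety is
\[
\{(q_2,q_3,\Delta)\mid\Delta^2=\det q_2\det q_3\ne0\},
\]
and $\bar H$ acts on $\Delta$ by the character $\det$. Put $\lambda=\Delta/\det q_3$, $q=q_2$ and $q'=\lambda q_3$. In these coordinates the quotient variety is an equivariant $\Gm$-torsor over the open part $Z^\circ=\{\det q\neq0\}$ of the smooth punctured cone
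\[
Z=\{(q,q')\in W\oplus(W\otimes\det)\mid\det q=\det q'\}\setminus0 .
\]

Let $V$ be the standard representation of $\OO_2$. Then $W=k\oplus V$, and $W\otimes\det\simeq\det\oplus\,V$ isometrically. In corresponding coordinates $(s,x)$ and $(s',x')$, the equation of $Z$ is
\[
s^2-s'^2=\langle x-x',x+x'\rangle .
\]
The part of $Z$ where $x\ne x'$ is an iterated torsor under vector bundles over $V\setminus0$. The part where $x=x'$ and $s=s'=0$ is $V\setminus0$. The rest consists of two copies of $\Gm\times V$, which $\bar H$ exchanges. Since $B\OO_2$ is Tate, as its action on $\P(V)$ shows, $[Z/\bar H]$ is Tate.

Finally, $Z\setminus Z^\circ$ has the three strata $q=0$, $q'=0$ and $q,q'\neq0$. These are $\Gm$-torsors over $\P(U_1)$ and a $\Gm^2$-torsor over $\P(U_1)^2$. They have Tate quotient stacks by the argument of the first paragraph. So $[Z^\circ/\bar H]$ is Tate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain1}]
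Take $R=\Z_{(p)}$. If $n>q$, then $\chi(\PGL_n/L(q,n-q))=\binom nq$ is prime to $p$. By Lemmas \ref{lFormal} (d) and \ref{lEuclid}, it is enough to treat the case $n=p$ and the case $n=4$, $p=2$.

For $n=p$ let $H=T\rtimes\Z/p$, where $T$ is the diagonal torus and $\Z/p$ is generated by the cyclic shift. Then $\chi(\PGL_p/H)=(p-1)!$ is prime to $p$. Let $W$ be the span of the elementary matrices $E_{i,i+1}$, $i\in\Z/p$. The $T$-orbits on $\P(W)$ are the coordinate tori. The group $\Z/p$ permutes the non-open ones freely, so their stabilisers in $H$ lie in $T$. The stabiliser on the open orbit is $\mu_p\times\Z/p$. Hence $BH$ is Tate, and so is $B\PGL_p$.

For $n=4$ write $\PGL_4=\SO(U\perp V)/\{\pm1\}$ with $\dim U=2$ and $\dim V=4$. Let $H=S(\OO(U)\times\OO(V))/\{\pm1\}$. Then $\chi(\PGL_4/H)=3$. Let $\mathcal S$ be the tautological bundle on the Grassmannian of planes in $V$. The bundle $\mathcal{H}om(\mathcal S,U)$ is $H$-equivariant of rank $4$ with top Chern number $1$. By Witt's theorem, $H$ has three orbits on the Grassmannian, according to the rank $0$, $1$ or $2$ of the restricted form. The Levi factors of the stabilisers are
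\begin{gather*}
(\SO_2\times\GL_2)/\{\pm1\}\simeq\Gm\times\GL_2,\\
S(\OO_2\times\Gm\times\OO_1\times\OO_1)/\{\pm1\}\simeq\OO_2\times\Gm,
\end{gather*}
and the group of Lemma \ref{lThreePlanes}. All three have Tate classifying spaces. By Lemma \ref{lFormal} (c) and (d), so do $H$ and $\PGL_4$.

For the integral statement let $M=M(\GL_N/\PGL_n)$. There is a triangle $M'\to M\to M''$ in $\DM(k;\Z)$ such that $M'$ is Tate and $M''$ receives no nonzero morphism from any Tate motive. Since the $\Z(j)$ are compact, both properties survive localisation at $p$. By what we have proved, $M''\otimes\Z_{(p)}$ is also Tate, hence zero. This holds for all $p$, so $M''=0$.
\end{proof}

The second theorem rests on the following consequence of the norm residue theorem. From now on $R=\F_p$, and $\HH^d$ is the Zariski sheaf associated with $H^d_{\text{\'et}}(-,\F_p)$. For a morphism $\iota\colon\Gm^d\to X$, let
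\[
z_\iota\colon\F_p(d)[d]\to M(\Gm^d)\to M(X)
\]
be its restriction to the top summand. This summand is the image of the idempotent $\prod_i(1-\pi_i)$, where $\pi_i$ replaces the $i$-th coordinate by $1$.

\begin{proposition}\label{pDetection}
Let $X$ be a smooth variety such that $M(X)$ is Tate. If $z_\iota\ne0$, then there is a class $a\in H^0(X,\HH^d)$ with $\iota^*a=(t_1)\cup\dots\cup(t_d)$.
\end{proposition}

\begin{proof}
Let $\tau\colon\F_p(-1)\to\F_p$ be given by a primitive $p$-th root of unity, and let $\eta\colon\F_p\to C$ be its cone. The norm residue theorem in the form of Beilinson--Lichtenbaum \cite{Vo11} gives, for smooth $Y$,
\[
\Hom(M(Y),C(b)[i])=H^{i-b}(Y,\HH^b).
\]
In particular $\Hom(\F_p,C(b)[i])$ is spanned by $\eta$ if $b=i=0$, and it vanishes otherwise. It follows that $\Hom(C(-1),C)=0$. Hence $\mathrm{id}\otimes\eta\colon C\to C\otimes C$ has a retraction $\mu$.

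For any motive $N$ consider the map
\[
\Hom(N,C)\to\Hom(\F_p,N\otimes C)^\vee,\qquad a\mapsto\bigl(w\mapsto\mu\circ(a\otimes\mathrm{id})\circ w\bigr).
\]
This is a natural transformation of cohomological functors that take direct sums to products. It is an isomorphism for all $N=\F_p(b)[i]$, hence for all Tate motives $N$. If $w=(\mathrm{id}\otimes\eta)\circ z$ for some $z\colon\F_p\to N$, then the pairing of $a$ with $w$ is $a\circ z$.

We apply this to $N=M(X)(-d)[-d]$ and $z=z_\iota$. If $w$ were zero, then $z$ would come from
\[
\Hom(\F_p,N(-1))=\Hom\bigl(\F_p(d+1)[d+1],M(X)[1]\bigr).
\]
This group vanishes. Indeed, $M(X)$ lies in nonpositive cohomological degrees for the homotopy $t$-structure, and the contraction $\underline{\Hom}(\F_p(1)[1],-)$ is $t$-exact \cite{De11}. So $w\ne0$, and there is an $a\in\Hom(N,C)=H^0(X,\HH^d)$ with $a\circ z\ne0$. Then $\iota^*a$ is a nonzero element of $H^0(\Gm^d,\HH^d)$. This space is spanned by $(t_1)\cup\dots\cup(t_d)$, so it remains to rescale $a$.
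\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain2}]
We keep the notation of Section \ref{sForms}. Embed $G$ in some $\SL_N$. Since $\GL_N/G\simeq\Gm\times\SL_N/G$, we must show that $M(X)$ is not Tate for $X=\SL_N/G$ and for $X=\mathcal M_{n,s}$. Both varieties carry an evident $G$-torsor $\xi$. The argument has three parts.

\begin{enumerate}
\item[\textbf{Step 1.}]
Every class in $H^0(X,\HH^d)$ defines a cohomological invariant of $G$. Moreover, there is a morphism $\iota\colon\Gm^d\to X$ such that $\iota^*\xi$ is induced, via $g^0$, from the covering of $\Gm^d$ by $p$-th powers.
\item[\textbf{Step 2.}]
The morphism $z_\iota$ is nonzero.
\item[\textbf{Step 3.}]
We have $\iota^*a=0$ for all $a\in H^0(X,\HH^d)$.
\end{enumerate}
By Proposition \ref{pDetection}, Steps 2 and 3 imply the Theorem.

\medskip

For Step 1, recall that a class in $H^0(X,\HH^d)$ can be evaluated at the $F$-points of $X$, for any field $F\supset k$. Its value is constant along every morphism $\A^1_F\to X$. So for the first assertion it suffices to check two things: every $G$-torsor over $F$ is a fibre of $\xi$, and $F$-points with isomorphic fibres are joined by a chain of affine lines.

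For $X=\SL_N/G$ this holds because $H^1(F,G)$ is the set of orbits of $\SL_N(F)$ on $X(F)$, and $\SL_N(F)$ is generated by elementary matrices. The group generated by $g^0$ lies in a maximal torus of $\SL_N$. Since $\operatorname{Pic}(\Gm^d)=0$, our torsor on $\Gm^d$ induces the trivial $\SL_N$-torsor, and a trivialisation gives $\iota$.

For $X=\mathcal M_{n,s}$ we have $X=U/G$, where $U$ is open in the space of $s$-tuples of matrices. The complement of $U$ has codimension $(s-1)(n-1)$, which exceeds $d$. The $F$-points of $X$ with a prescribed fibre are the images of the $F$-points of the corresponding twist of $U$. This twist is a vector space minus a closed subset of codimension at least two. It has $F$-points, and any two of them are joined by lines to a general third one. Similarly, twisting the space of $s$-tuples by our torsor on $\Gm^d$ gives a globally generated vector bundle. A general section avoids a closed subset of codimension greater than $d$, and this gives $\iota$.

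\medskip

For Step 2, let $t=(t_1,\dots,t_d)\in\Gm^d(K)$. Let $t_I$ be obtained from $t$ by replacing the coordinates with index in $I$ by $1$. Suppose that $z_\iota=0$. Extending scalars to $K$ and composing with the point $t$, we find
\[
\sum_I(-1)^{|I|}[\iota(t_I)]=0\quad\text{in}\quad\Hom(\F_p,M(X_K))=H_0^S(X_K,\F_p);
\]
see \cite{MVW06} for the last equality. Apply the homomorphism $\Phi$ of Corollary \ref{cSuslin}. The fibre of $\xi$ at $\iota(t_I)$ is $\xi_g$, where $g$ arises from $g^0$ by replacing the entries with index in $I$ by $1$. If $I$ is nonempty, then $\varphi(g)=0$. Thus we get $\varphi(g^0)=0$, contrary to (\ref{fNonzero}).

\medskip

For Step 3, the class $\iota^*a$ is a multiple of $(t_1)\cup\dots\cup(t_d)$, so it is determined by its image in $H^d(K)$. By Step 1 this image is the value at $\xi_{g^0}$ of a cohomological invariant of degree $d$. It vanishes by Proposition \ref{pInvariants}.
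\end{proof}

\begin{remark}\label{rFour}
For $X=\SL_N/G$, Steps 1 and 2 work whenever $p\mid n$. The threshold in the two theorems thus comes entirely from Proposition \ref{pInvariants}. For $n=p$ the torsor $\xi_{g^0}$ is detected by the Brauer class. For $n=4$ it is detected by the invariant of degree four that Rost, Serre and Tignol \cite{RST06} extract from the trace form. Note also that Theorem \ref{tMain2} does not decide whether $\mathcal M_{n,s}$ is stably rational, because being mixed Tate is not a birational property.
\end{remark}

\begin{thebibliography}{MVW06}

\bibitem[Be16]{Be16} D. Bergh, \emph{Motivic classes of some classifying stacks}, J. Lond. Math. Soc. \textbf{93} (2016).

\bibitem[BM13]{BM13} S. Blinstein, A. Merkurjev, \emph{Cohomological invariants of algebraic tori}, Algebra Number Theory \textbf{7} (2013).

\bibitem[Bo87]{Bo87} F. Bogomolov, \emph{The Brauer group of quotient spaces of linear representations}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{51} (1987).

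\bibitem[CGR06]{CGR06} V. Chernousov, P. Gille, Z. Reichstein, \emph{Resolving $G$-torsors by abelian base extensions}, J. Algebra \textbf{296} (2006).

\bibitem[De11]{De11} F. D\'eglise, \emph{Modules homotopiques}, Doc. Math. \textbf{16} (2011).

\bibitem[GMS03]{GMS03} S. Garibaldi, A. Merkurjev, J.-P. Serre, \emph{Cohomological invariants in Galois cohomology}, University Lecture Series \textbf{28}, Amer. Math. Soc., 2003.

\bibitem[Ka86]{Ka86} K. Kato, \emph{A Hasse principle for two dimensional global fields}, J. Reine Angew. Math. \textbf{366} (1986).

\bibitem[Le19]{Le19} M. Levine, \emph{Motivic Euler characteristics and Witt-valued characteristic classes}, Nagoya Math. J. \textbf{236} (2019).

\bibitem[MVW06]{MVW06} C. Mazza, V. Voevodsky, C. Weibel, \emph{Lecture notes on motivic cohomology}, Clay Mathematics Monographs \textbf{2}, Amer. Math. Soc., 2006.

\bibitem[Me10]{Me10} A. Merkurjev, \emph{A lower bound on the essential dimension of simple algebras}, Algebra Number Theory \textbf{4} (2010).

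\bibitem[Pe08]{Pe08} E. Peyre, \emph{Unramified cohomology of degree $3$ and Noether's problem}, Invent. Math. \textbf{171} (2008).

\bibitem[RY02]{RY02} Z. Reichstein, B. Youssin, \emph{A birational invariant for algebraic group actions}, Pacific J. Math. \textbf{204} (2002).

\bibitem[Re06]{Re06} M. Reineke, \emph{Counting rational points of quiver moduli}, Int. Math. Res. Not. (2006).

\bibitem[RST06]{RST06} M. Rost, J.-P. Serre, J.-P. Tignol, \emph{La forme trace d'une alg\`ebre simple centrale de degr\'e $4$}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006).

\bibitem[Sa85]{Sa85} D. Saltman, \emph{The Brauer group and the center of generic matrices}, J. Algebra \textbf{97} (1985).

\bibitem[To16]{To16} B. Totaro, \emph{The motive of a classifying space}, Geom. Topol. \textbf{20} (2016).

\bibitem[Vi07]{Vi07} A. Vistoli, \emph{On the cohomology and the Chow ring of the classifying space of $\PGL_p$}, J. Reine Angew. Math. \textbf{610} (2007).

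\bibitem[Vo11]{Vo11} V. Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. \textbf{174} (2011).

\end{thebibliography}

\end{document}
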